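\documentclass[10pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks, citecolor=cyan, linkcolor=magenta]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\del}{\partial}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\define}[1]{\textit{#1}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Flows with no transverse foliation or contact structure]{Pseudo-Anosov flows with no transverse foliation or contact structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct pseudo-Anosov flows on closed hyperbolic $3$--manifolds that are transverse to no foliation and to no contact structure of either sign. These flows have no perfect fits and are transverse to closed surfaces, so the converse of the Gabai--Mosher theorem fails even when foliations of infinite depth are allowed. The obstruction is local: we exhibit a compact piece of a pseudo-Anosov flow that occurs in no nonwandering flow transverse to a foliation of an irreducible manifold. In the positive direction, we prove that transversality to a taut foliation survives cutting and regluing a nonwandering flow along transverse surfaces of genus at least two.
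\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A conjecture of Thurston and Calegari predicts that the taut foliations of a hyperbolic $3$--manifold can be sorted according to the pseudo-Anosov flows that are almost transverse to them. Landry--Taylor showed that a finite depth foliation has only finitely many such flows \cite{LT}, and Gabai--Li showed that a closed hyperbolic $3$--manifold carries only finitely many pseudo-Anosov flows altogether \cite{GL}. This article is about the other half of the program, which Massoni--Zung place at the start of \cite{MZ}: \emph{given a flow, is there a foliation transverse to it?}

\subsection{Motivation}
For circle bundles the answer is the Milnor--Wood inequality \cite{Mil, Wood}, and the obstruction has a sign. A Seifert fibration with no transverse foliation is still transverse to a contact structure, positive or negative according to its Euler number; see \cite{Gir01, LM}. Zung found pseudo-Anosov flows with no transverse foliation on certain surgeries of the knot $10_{145}$ \cite{Zung}, and these have a sign as well. The knot is fibered, so the construction of Thurston--Winkelnkemper \cite{TW} gives a transverse contact structure.

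By the theorems of Eliashberg--Thurston \cite{ET} and Massoni \cite{Mas}, a smooth nonwandering flow on an irreducible manifold is transverse to a foliation exactly when it is transverse to contact structures of both signs. The examples above therefore suggest a trichotomy, in which every pseudo-Anosov flow is either positively twisted, negatively twisted, or transverse to a foliation. So we ask: \emph{is every pseudo-Anosov flow transverse to a contact structure?}

A second question comes from the theory of finite depth foliations. Every taut surface $\Sigma$ in a closed hyperbolic $3$--manifold is a union of leaves of a finite depth foliation \cite{Gab83}, and the construction of Gabai--Mosher \cite{Mos96, LTs} produces a pseudo-Anosov flow almost transverse to this foliation. Conversely, a closed surface transverse to a pseudo-Anosov flow is taut \cite{Mos92}. Such a surface certifies that the Euler class of the flow has dual Thurston norm one, and it is a natural first leaf from which to build a foliation. \emph{Is a pseudo-Anosov flow that is transverse to a closed surface almost transverse to some foliation, of any depth?}

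\subsection{Results}
One family of examples answers both questions in the negative.

\begin{theorem}[No transverse structures]\label{th:main}
For each $g\ge 2$ there are infinitely many closed, oriented, hyperbolic $3$--manifolds $M$ carrying a pseudo-Anosov flow $\phi$ without perfect fits such that:
\begin{enumerate}
\item $\phi$ is transverse to a closed surface of genus $g$;
\item $\phi$ is not almost transverse to any foliation, nor to any tight contact structure; and
\item $\phi$ is not transverse to any contact structure, positive or negative.
\end{enumerate}
In fact, if $\alpha$ is any smooth $1$--form that is positive on $\phi$, then $\alpha\wedge d\alpha$ takes both signs.
\end{theorem}

The Milnor--Wood obstruction for a circle bundle is global, in that it disappears as soon as one fiber is removed. Ours is carried by a proper submanifold. By a \define{piece} we mean a compact $3$--manifold together with a flow transverse to its boundary.

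\begin{theorem}[A forbidden piece]\label{th:piece}
Each flow in Theorem~\ref{th:main} has a piece $B$, bounded by two transverse surfaces of genus $g$, with the following property. If a nonwandering flow on a closed, oriented, irreducible $3$--manifold contains a copy of $B$, then it is not transverse to any foliation.
\end{theorem}

Thus no modification of $\phi$ outside $B$ can repair it. The tool that localizes the obstruction also gives an existence theorem, which shows that transversality to a taut foliation depends on the pieces of a flow and not on how they are assembled.

\begin{theorem}[Regluing]\label{th:reglue}
Let $\phi$ be a smooth nonwandering flow on a closed oriented $3$--manifold $M$, transverse to a closed surface $\Sigma$ whose components have genus at least two. Suppose that each piece obtained by cutting along $\Sigma$ occurs in some nonwandering flow that is transverse to a foliation of a closed, oriented, irreducible $3$--manifold. Then $\phi$ is transverse to a taut foliation.
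\end{theorem}

Here the pieces may come from different manifolds, and the given foliations need not be related along $\Sigma$ in any way.

Let us also say what we do not prove. Our theorems concern a fixed flow, given by a vector field as in Section~\ref{sec:flows}. They do not classify the flows transverse to a given foliation, and they leave open whether every manifold with a pseudo-Anosov flow carries a tight contact structure. They do show that such a structure cannot always be taken transverse to the flow. The manifolds in Theorem~\ref{th:main} have positive first Betti number, and so they carry taut foliations that are transverse to other flows.

\subsection{Closing up a piece}\label{sec:idea}
If a positive and a negative contact structure are transverse to the same nonwandering flow, then both are tight. So on a manifold with no tight contact structures, a transverse positive contact structure rules out a transverse negative one. We build a piece $B_\mu$ that has a transverse positive confoliation and a connected summand carrying no tight contact structure. It cannot be part of a pseudo-Anosov flow, but Dehn surgery on two closed orbits turns it into a piece $B$ that is. We choose the surgeries so that any transverse negative contact structure on $B$ gives one on $B_\mu$.

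To get a contradiction we must close up $B_\mu$, without knowing how the negative contact structure meets its boundary. This is done in Section~\ref{sec:surface}, where we show that any two tight boundary conditions can be joined across a product while remaining transverse to the flow. Hence $B$ carries no transverse tight negative contact structure. In Sections~\ref{sec:monodromy} and~\ref{sec:filling} we fit $B$ and its mirror image into a single pseudo-Anosov flow with an orientation-reversing symmetry. The symmetry turns any transverse contact structure into a pair of opposite signs, and so forces it to be tight.

\subsection{Connections to the literature}
The closest earlier work is that of Zung \cite{Zung} and Massoni--Zung \cite{MZ}, who study the set of surgeries on a flow that admit a transverse foliation by means of contact structures. The fact that a transverse contact structure persists when surgery slopes move in one direction is central to \cite{MZ}, and we use it in the same way. Starting from an overtwisted open book and changing the filling to get pseudo-Anosov examples is in the spirit of Baldwin--Etnyre \cite{BE}.

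Lemma~\ref{lem:sources} is a version of Giroux's elimination lemma \cite{Gir91} in which the surface moves along a prescribed flow. Proposition~\ref{prop:join} and Theorem~\ref{th:reglue} should be compared with the analysis of tight contact structures on $\Sigma\times I$ by Honda--Kazez--Mati\'c \cite{HKM03}, and with the fully marked surface theorem of Gabai--Yazdi \cite{GY}. Neither of these keeps track of a given flow. Our transverse surfaces are cross-cut surfaces in the sense of Cooper--Long--Reid \cite{CLR}.

\section{Background}\label{sec:background}

\subsection{Flows, pieces, and blowups}\label{sec:flows}
Every flow in this article is generated by a continuous, nowhere vanishing vector field, and we ignore parameterizations. The boundary of a piece $B$ is the union of an entering part $\del_-B$ and an exiting part $\del_+B$. A \define{copy} of $B$ in another flow is the image of a smooth embedding that respects oriented orbits. A plane field or surface transverse to a flow on an oriented manifold is cooriented by the flow, and hence oriented. Foliations have $C^1$ leaves and continuous tangent plane fields.

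Our pseudo-Anosov flows are obtained from suspensions by Fried's surgery \cite{Fri83}. They are topological pseudo-Anosov flows, in the terminology of \cite{AT}, and are generated by Lipschitz vector fields that are smooth away from the singular orbits.

A \define{dynamic blowup} \cite{Mos96} modifies such a flow in small tubular neighborhoods of some singular orbits, keeping it transverse to their meridian disks. In a meridian disk of a $p$--pronged orbit, the star formed by the $2p$ stable and unstable prongs is replaced by a tree with the same ends. This tree is invariant under the return map, its edges are oriented by the dynamics, and its vertices have valence at least four. A dynamic blowup of a transitive flow is transitive. A plane field is \define{almost transverse} to $\phi$ if it is transverse to a possibly trivial dynamic blowup of $\phi$.

\subsection{Contact structures}
A smooth plane field $\ker\alpha$ is a \define{positive contact structure} if $\alpha\wedge d\alpha>0$ and a \define{positive confoliation} if $\alpha\wedge d\alpha\ge0$. Negative ones are defined by the opposite inequalities. We use the following three results.

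\begin{theorem}[Approximation; \cite{ET, Bow, KR}]\label{th:approx}
On a closed oriented $3$--manifold other than $S^2\times S^1$, every positive confoliation is a $C^0$ limit of positive contact structures. Every cooriented foliation is a $C^0$ limit of positive contact structures, and also of negative ones.
\end{theorem}

\begin{theorem}[Massoni \cite{Mas}]\label{th:massoni}
Suppose that a smooth flow on a closed oriented $3$--manifold is transverse to a tight positive contact structure and to a tight negative contact structure. Then it is transverse to a foliation.
\end{theorem}

From now on, $Y$ denotes the connected sum of the Poincar\'e sphere with its mirror image.

\begin{theorem}[Etnyre--Honda \cite{EH}, Colin \cite{Col}]\label{th:EH}
A closed oriented $3$--manifold with $Y$ as a connected summand carries no tight contact structure of either sign.
\end{theorem}

The next lemma is well known; see \cite{Sul, ET, CF}.

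\begin{lemma}[Tight pairs]\label{lem:pairs}
Let $\xi_+$ and $\xi_-$ be cooriented plane fields on a closed oriented $3$--manifold $M$.
\begin{enumerate}
\item If each point lies on a loop that is positively transverse to both, then there is a closed $2$--form $\omega$ that is positive on both.
\item If there is such an $\omega$, and $\xi_+$ and $\xi_-$ are positive and negative contact structures respectively, then both are tight.
\end{enumerate}
In particular, contact structures of opposite signs that are transverse to a common nonwandering flow are tight.
\end{lemma}

\begin{proof}
A thin tube about such a loop supports a closed $2$--form, pulled back from its meridian disk, that is nonnegative on both plane fields and positive on them near the loop. A finite sum of these proves $(1)$. For $(2)$, write $\xi_+=\ker\alpha$. When $\epsilon>0$ is small, $\omega+\epsilon\, d(s\alpha)$ is a symplectic form on $[-1,1]\times M$ that weakly fills $(M,\xi_+)\sqcup(-M,\xi_-)$. Weakly semi-fillable contact structures are tight \cite[Chapter 3]{ET}. For the last statement, close up orbit segments that nearly return.
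\end{proof}

We will often use a \define{slow cutoff}. This is a function $\sigma(r)\in[0,1]$, equal to $1$ near $r=0$, whose support and whose value of $\sup|r\sigma'(r)|$ are both as small as we please.

\subsection{Subsurface projections}
Let $S$ be an orientable surface of finite type and let $W$ be an essential subsurface, possibly an annulus. A multicurve \define{cuts} $W$ if it has nonempty projection to the curve graph of $W$. For two such multicurves, $d_W$ is the diameter of the union of their projections. Two subsurfaces \define{overlap} if the boundary of each cuts the other. There is a constant $C_0=C_0(S)$ with the following properties \cite{MM2, Beh}.
\begin{itemize}
\item Disjoint multicurves that cut $W$ have $d_W\le C_0$.
\item If $W$ and $W'$ overlap, $\gamma$ cuts both, and $d_W(\gamma,\del W')>C_0$, then $d_{W'}(\gamma,\del W)\le C_0$.
\item For two fixed multicurves, $d_W>C_0$ for only finitely many $W$.
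\end{itemize}
In addition, a pseudo-Anosov map of $W$ has positive translation length on its curve graph \cite{MM1}. For the annulus about a curve $\gamma$, the $n$th power of the Dehn twist about $\gamma$ moves projections by $|n|$, up to a bounded error, and multitwists about other curves disjoint from $\gamma$ move them a bounded amount.

\section{Contact structures near a transverse surface}\label{sec:surface}

In this section $\Sigma$ is a closed, connected, oriented surface of genus at least two. We discuss positive contact structures; reversing the orientation of $\Sigma$ gives the same statements for negative ones.

A plane field on $\Sigma\times\R$ that is transverse to $\del_z$ is the kernel of a unique form $\alpha=dz+\beta_z$, where $\beta_z$ is a path of $1$--forms on $\Sigma$. We have $\alpha\wedge d\alpha=dz\wedge(d\beta_z-\beta_z\wedge\dot\beta_z)$, and we call the path \define{positive} if
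\begin{equation}\label{eq:positive}
d\beta_z-\beta_z\wedge\dot\beta_z>0.
\end{equation}
This condition is open and is affine in $\dot\beta_z$, so a concatenation of positive paths can be smoothed to a positive path.

An area form turns a $1$--form $\beta$ into a vector field directing its kernel, whose divergence has the sign of $d\beta$. By \eqref{eq:positive}, the forms on a positive path have positive divergence at their zeros. In particular, they have no sinks. We call $\beta$ a \define{saddle form} if all of its zeros are nondegenerate saddles with positive divergence.

\subsection{Removing sources}
For a function $\zeta$ on $\Sigma$, the form \define{induced} on the graph $z=\zeta$ is $\beta_\zeta+d\zeta$. Replacing $z$ by $z-\zeta$ makes this graph the zero level and does not change $\del_z$.

\begin{lemma}[Removing sources]\label{lem:sources}
Let $\xi$ be a tight positive contact structure on $\Sigma\times(-1,1)$ that is transverse to $\del_z$. Then there is a graph on which the induced form is a saddle form.
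\end{lemma}

\begin{proof}
After a $C^\infty$--small perturbation of the zero level, its characteristic foliation is Morse--Smale \cite{Gir91}. It suffices to show that if there is a source $e$, then we can pass to a graph with two fewer zeros, all nondegenerate.

Some orbit runs from $e$ to a saddle. Otherwise, as there are no sinks, each orbit leaving $e$ spirals onto one side of an attracting closed orbit. By connectedness, they all spiral onto the same side of the same closed orbit. That orbit then bounds an overtwisted disk.

We first make the linear part at $e$ scalar. Write it as $\lambda I+A$, where $\lambda>0$ and $A$ is traceless. The matrices $\lambda I+sA$ with $0\le s\le 1$ have determinant $\lambda^2+s^2\det A>0$. The linear field $A$ corresponds to $dq$ for a quadratic function $q$, and we pass to the graph of $-\sigma q$ for a slow cutoff $\sigma$. This creates no zeros and keeps the divergence positive on a small disk about $e$ whose boundary is crossed outward. That disk therefore contains no closed orbit, so there is still an orbit from $e$ to a saddle. By Sternberg's linearization theorem, the closure of this orbit is a smooth arc that extends to a slightly longer invariant arc.

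Choose oriented coordinates $(x,y)$ in which this longer arc is $J\times\{0\}$, with $J$ a compact interval, the source at $x=0$, and the saddle at $x=1$. Write $\beta_z=P\,dx+Q\,dy$, so that the vector field is $(Q,-P)$ and $P$ vanishes when $y=z=0$. Along $y=z=0$, set
\[
u=Q,\qquad v=-\del_yP,\qquad w=\del_zP.
\]
Then $u>0$ on $(0,1)$, $u<0$ outside $[0,1]$, and $v(0),v(1)>0$. Choose $\Lambda$ so that $v+(\Lambda+w)u>0$ on $[0,1]$. Let $\rho\ge0$ be supported in the interior of $J$ and equal to $Ce^{\Lambda x}$ on $[0,1]$, where $C$ is so large that $\rho>u$ on $J$.

Now take $\zeta=-\rho(x)\sigma(|y|)\,y$, with $\sigma$ a slow cutoff. On the thin box lying over $J$ and the support of $\sigma$, the induced form is
\[
-y\bigl(v+\sigma(\rho'+\rho w)+o(1)\bigr)\,dx+\bigl(u-\sigma\rho+o(1)\bigr)\,dy,
\]
where the errors are uniformly as small as we like. On $y=0$ we have $\sigma=1$, and the second coefficient is nonzero. Elsewhere, it is enough by compactness to check that
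\[
u=\sigma\rho,\qquad v+\sigma(\rho'+\rho w)=0
\]
have no common solution $(x,\sigma)\in J\times[0,1]$. The first equation forces $x\in[0,1]$, and the second then reads $v+(\Lambda+w)u=0$, which is false. So the box contains no zeros, and nothing has changed outside of it.
\end{proof}

\subsection{Joining saddle forms}
The reason for removing sources is that a saddle form can be rotated while keeping positive divergence at its zeros.

\begin{lemma}[Positive loops]\label{lem:loop}
Every saddle form $\beta$ lies on a periodic positive path.
\end{lemma}

\begin{proof}
Near each zero, choose oriented coordinates in which
\[
\beta=\lambda_1x\,dy+\lambda_2y\,dx+O(x^2+y^2),\qquad \lambda_1>\lambda_2>0,
\]
and fix a metric on $\Sigma$ that is Euclidean in these charts. Let $\beta''$ be the sum over all zeros of the forms $\frac12(\lambda_1-\lambda_2)\,\sigma\cdot(x\,dy-y\,dx)$, where $\sigma$ is a cutoff of small support, and put $\beta'=\beta-\beta''$. Comparing coefficients shows that $\beta'$ has the same zeros as $\beta$, and that $|\beta''|\le\kappa|\beta'|$ for some $\kappa<1$. At a zero, $\beta'$ agrees to first order with a multiple of $d(xy)$, so both $d\beta'$ and $d{*\beta'}$ vanish there.

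For $n>0$, set
\[
\beta_z=\beta''+\cos(nz)\,\beta'-\sin(nz)\,{*\beta'}.
\]
Then $-\beta_z\wedge\dot\beta_z$ is at least $n(1-\kappa)|\beta'|^2$ times the area form. The forms $d\beta_z$ are uniformly bounded, and they are positive on a neighborhood of the zeros that is independent of $n$ and $z$. So \eqref{eq:positive} holds for large $n$.
\end{proof}

\begin{lemma}\label{lem:connected}
Any two saddle forms are joined by a smooth path of saddle forms.
\end{lemma}

\begin{proof}
Each has $|\chi(\Sigma)|>0$ zeros. Join the two zero sets by a braid in $\Sigma\times[0,1]$. The $2\times2$ matrices with negative determinant and positive trace form a connected set, so we can extend the two forms over a thin tube about each strand, with a saddle of positive divergence on the strand at each level. Let $E$ be the complement of the tubes. The only obstruction to extending over $E$ without zeros is a class $o\in H^2(E,\del E)\cong H_1(E)$, represented by the zero set of a generic extension.

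The zero sets of any two generic sections over $\Sigma\times[0,1]$ with the given boundary values are homologous. Hence rerouting a strand around a loop changes the image of $o$ in $H_1(\Sigma)$ by the class of that loop, up to sign. We may therefore assume that this image is zero, so that $o$ is a sum of meridians of strands.

The linear parts at a zero of the loop in Lemma~\ref{lem:loop} form a loop of saddles with positive divergence, along which the value at any nearby point winds once. Inserting this loop or its inverse along a strand changes $o$ by a meridian of either sign. So we can arrange that $o=0$.
\end{proof}

\begin{proposition}[Joining]\label{prop:join}
There is a positive path from any saddle form to any other.
\end{proposition}

\begin{proof}
Let $\beta_z$, $0\le z\le T$, be a positive loop based at a saddle form $\beta$. If $\eta_0$ and $\eta_1$ are $C^1$--small, then $\beta_z+(1-z/T)\eta_0+(z/T)\eta_1$ is a positive path from $\beta+\eta_0$ to $\beta+\eta_1$. So $\beta$ has a neighborhood in which every ordered pair of forms is joined by a positive path. Cover the path from Lemma~\ref{lem:connected} by finitely many such neighborhoods and concatenate.
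\end{proof}

\subsection{Proof of Theorem~\ref{th:reglue}}
By Theorem~\ref{th:approx} and Lemma~\ref{lem:pairs}, each piece carries tight contact structures of both signs that are transverse to the flow. Fix a sign. Applying Lemma~\ref{lem:sources} in flow collars of the boundary, trim each piece so that the forms induced on its boundary are saddle forms. The part of $M$ that has been trimmed away consists of one product for each component of $\Sigma$, foliated by orbit segments. After reparameterizing these segments, Proposition~\ref{prop:join} extends the contact structure across each product.

Thus $\phi$ is transverse to contact structures of both signs. They are tight by Lemma~\ref{lem:pairs}, and Theorem~\ref{th:massoni} gives a transverse foliation. It is taut because $\phi$ is nonwandering. \qed

\section{A symmetric monodromy}\label{sec:monodromy}

Next we construct the pseudo-Anosov map whose suspension we will fill. To obtain the symmetry, we work on a nonorientable surface and then pass to its orientation double cover.

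\subsection{The surface}
Fix $g\ge2$. Let $R$ and $Q$ be orientable surfaces of genus $g-1$ and $1$, each with two boundary circles. Glue them to get a closed \emph{nonorientable} surface $F_0$, and call the two gluing circles $a$ and $a'$. An orientation of $Q$ extends to orientations of $F_0\ssm a$ and of $F_0\ssm a'$. By the classification of surfaces, there is a homeomorphism $f_0$ of $F_0$ such that
\begin{itemize}
\item $f_0(a)=a'$, and $f_0$ takes the $Q$--side of $a$ to the $R$--side of $a'$;
\item $f_0\colon F_0\ssm a\to F_0\ssm a'$ preserves orientation; and
\item $f_0$ is the identity on a disk in $Q$.
\end{itemize}
Remove a smaller open disk from this disk, and take the boundary connected sum with an open book for $Y$ that has connected binding. We obtain a surface $F$ with one boundary circle and a homeomorphism $f$ that is the identity on a collar of $\del F$. Mark a point $p$ in this collar. Let $c$ be a curve in the collar that cobounds with $\del F$ an annulus containing $p$.

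The surface $Z=F\ssm(a\cup\{p\})$ is orientable. Let $b$ be the map that pushes $p$ around a loop filling $F\ssm a$. By Kra's theorem \cite{Kra}, $b$ is pseudo-Anosov on $Z$. Writing $T$ for Dehn twists, we consider the maps
\begin{equation}\label{eq:monodromy}
f\circ b^{\,\ell}\circ(T_{\del F}T_c^{-1})^k\circ T_a^{\,n}.
\end{equation}
Each takes $a$ to $a'$. Once $p$ is forgotten, each is isotopic to $f\circ T_a^n$ by an isotopy that is constant on $a\cup\del F$.

Let $S$ be the orientation double cover of $F$ and let $\iota$ be its deck involution. Let $h$ be the orientation-preserving lift of \eqref{eq:monodromy}, which commutes with $\iota$. The surface $Z$ has two lifts $Z_\pm$, which meet along the two lifts $a_\pm$ of $a$. We write $K_\pm$, $p_\pm$, and $c_\pm$ for the lifts of $\del F$, $p$, and $c$ that belong to $Z_\pm$. When discussing curve graphs and flat structures, we regard $K_\pm$ and $p_\pm$ as punctures.

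A \define{cylinder curve} of a pseudo-Anosov map is a curve that is homotopic to a closed geodesic missing all singularities and punctures of its flat structure.

\begin{proposition}[The monodromy]\label{prop:monodromy}
The integers $\ell,k,n$ can be chosen so that:
\begin{enumerate}
\item $h$ is pseudo-Anosov;
\item its fractional Dehn twist coefficient at $K_+$ is nonzero;
\item $a_+$ and $a_-$ are cylinder curves; and
\item its invariant foliations have exactly one prong at each of $K_\pm$ and $p_\pm$.
\end{enumerate}
\end{proposition}

\subsection{Large projections}
The proof uses two standard facts, whose proofs we include.

\begin{lemma}\label{lem:chain}
Let $\chi$ be a homeomorphism of $S$ and let $W$ be a subsurface that overlaps $\chi W$. Suppose that $D=d_W(\chi^{-1}\del W,\chi\del W)>3C_0$. Then
\begin{enumerate}
\item $d_W(\chi^{-i}\del W,\chi^{i}\del W)\ge D-2C_0$ for all $i\ge1$, and
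\item no $\chi$--periodic curve cuts $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $W_j=\chi^jW$. Say that a multicurve $\gamma$ \define{precedes} $W_j$ if it cuts $W_j$ and $d_{W_j}(\gamma,\del W_{j+1})>C_0$. In this case $\gamma$ crosses $\del W_{j+1}$, so it cuts $W_{j+1}$ and $d_{W_{j+1}}(\gamma,\del W_j)\le C_0$. Hence $\gamma$ precedes $W_{j+1}$, and so all later terms.

Since $\del W_i$ precedes $W_{i+1}$, we find that $d_{W_j}(\del W_i,\del W_{j-1})\le C_0$ for all $i<j$. Symmetrically, $d_{W_j}(\del W_i,\del W_{j+1})\le C_0$ for all $i>j$. This proves $(1)$, and it shows that the $W_j$ are distinct.

Suppose that a periodic curve $\gamma$ cuts $W$. After possibly inverting $\chi$, it precedes $W_0$. Then $d_{W_j}(\gamma,\del W_{j-1})\le C_0$ for all $j\ge1$, and hence for all $j$ by periodicity. So $d_{W_j}(\gamma,\del W_1)\ge D-2C_0>C_0$ for every $j\le0$, which is impossible.
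\end{proof}

The second fact goes back to Rafi \cite{Raf}. We write $d_\gamma$ for distance in the annulus about $\gamma$.

\begin{lemma}\label{lem:cylinder}
There is a constant $C_1=C_1(S)$ with the following property. Suppose that a power of $\chi$ is pseudo-Anosov, that $\chi\gamma$ crosses the curve $\gamma$, and that $d_\gamma(\chi^{-1}\gamma,\chi\gamma)\ge C_1$. Then $\gamma$ is a cylinder curve.
\end{lemma}

\begin{proof}
Letting $i\to\infty$ in Lemma~\ref{lem:chain}, the two invariant foliations are far apart in $d_\gamma$. Work in the universal cover of the punctured surface, and let $\gamma$ also denote a corresponding deck transformation. If $C_1$ is large, there are a nonsingular horizontal leaf $H$ and a nonsingular vertical leaf $V$, both crossing the axis of $\gamma$, such that $V$ meets $\gamma^{-1}H$, $H$, and $\gamma H$.

The leaves $H,\gamma H,V,\gamma V$ then bound a disk with four right angles. By the Gauss--Bonnet formula, it is a Euclidean rectangle $\Delta$. It has opposite corners $x=H\cap V$ and $\gamma x$. The rectangles $\Delta$ and $\gamma\Delta$ occupy opposite quadrants at $\gamma x$, because $\gamma H$ separates $H$ from $\gamma^2H$, and similarly for $V$. So the translates of the diagonal from $x$ to $\gamma x$ form an invariant straight line that misses the singularities.
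\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:monodromy}]
We choose $\ell$, then $k$, then $n$.

The subsurfaces $Z_+$ and $hZ_+$ overlap, since the first contains a lift of $a'$ and the second a lift of $a$ as a nonperipheral curve. The multicurve $h\del Z_+$ is the preimage of $a'$ and does not depend on the parameters. The twists in \eqref{eq:monodromy} preserve $Z_+$ and $c_+$, and $b$ is pseudo-Anosov on $Z$. So $d_{Z_+}(h^{-1}\del Z_+,c_+)\to\infty$ as $\ell\to\infty$, independently of $k$ and $n$. Fix $\ell$ so that Lemma~\ref{lem:chain} applies to $h$ and $Z_+$ for all $k$ and $n$, and so that $b^\ell c$ crosses $c$.

Now no periodic curve of $h$ cuts $Z_+$, and by symmetry none cuts $Z_-$. The only other essential curves are $a_\pm$, and their images under $h$ cut $Z_+$ or $Z_-$. So $h$ has no periodic curves, and $(1)$ holds for all $k$ and $n$.

Since $f$ fixes $c$, the curve $hc_+$ crosses $c_+$. It is independent of $k$ and $n$, whereas $h^{-1}c_+$ is twisted $k$ times about $c_+$. So for large $k$ and every $n$, Lemma~\ref{lem:cylinder} shows that $c_+$ is a cylinder curve. Its geodesic representative bounds a disk containing the two punctures $K_+$ and $p_+$. By the Gauss--Bonnet formula, the numbers $m$ of prongs at the punctures and singularities of this disk satisfy $\sum(2-m)=2$. Each puncture contributes at most $1$ and the other singularities contribute negatively. So both punctures have one prong, and $(4)$ follows by symmetry.

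The fractional Dehn twist coefficient at $K_+$ is a homogeneous quasimorphism \cite{IK}. It equals $1$ on the twist about $K_+$ and vanishes on multitwists about other curves. So its value on $h$ is $\pm k$, up to an error independent of $k$ and $n$. We fix $k$ so large that $(2)$ and $(4)$ hold for all $n$.

It remains to choose $n$. Write $h=h_0T^n$, where $T$ is the lift of $T_a$. As $h_0$ is pseudo-Anosov, there is a least $j\ge1$ for which $h_0^j(a_+\cup a_-)$ crosses $a_+\cup a_-$. By the minimality of $j$,
\[
h^j(a_\pm)=h_0^j(a_\pm)\qquad\text{and}\qquad h^{-j}(a_\pm)=T^{-n}h_0^{-j}(a_\pm).
\]
Let $\chi$ be one of $h^j$ and $\iota h^j$, chosen so that $\chi a_+$ crosses $a_+$. Then $d_{a_+}(\chi^{-1}a_+,\chi a_+)\to\infty$ as $n\to\infty$. Since $\chi^2=h^{2j}$, Lemma~\ref{lem:cylinder} and symmetry give $(3)$ for large $n$.
\end{proof}

\section{Flows and fillings}\label{sec:filling}

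Fix parameters as in Proposition~\ref{prop:monodromy}, and from now on let $h$ denote the pseudo-Anosov representative. The class of $\iota$ has order two and commutes with that of $h$, so it fixes the axis of $h$ in Teichm\"uller space pointwise. We may therefore take $\iota$ to be an orientation-reversing isometric involution of the flat structure that commutes with $h$.

\subsection{The suspension and its two pieces}
Let $N$ be the mapping torus of $h$, with the punctures $K_\pm,p_\pm$ blown up to four boundary tori. Its interior is hyperbolic by Thurston's theorem. Let $t$ be the suspension parameter, so that $dt$ is a closed $1$--form that is positive on the suspension flow. Near a boundary torus or a singular orbit there are coordinates $(r,\vartheta,t)$, with $(\vartheta,t)$ taken modulo a lattice, in which the flow is
\begin{equation}\label{eq:local}
\dot r=\lambda r\cos2\vartheta,\qquad\dot\vartheta=-\lambda\sin2\vartheta,\qquad\dot t=1.
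\end{equation}
Here $\lambda$ is the logarithm of the stretch factor. Along a singular orbit we use these polar coordinates, with the angle rescaled, to define the smooth structure. Then the flow is Lipschitz, and $\iota$ induces an orientation-reversing diffeomorphism of $N$ that preserves it.

Represent $a_+$ by a nonsingular closed geodesic and $a_-$ by its image under $\iota$. The four geodesics $a_\pm$, $h(a_\pm)$ represent distinct classes that do not cross, so they are simple and pairwise disjoint. They cut out two copies of $R$, which contain no punctures. Let $\Sigma$ be the union of these copies of $R$, at level $t=0$, with the flow annuli $a_\pm\times[0,1]$. By the first condition on $f_0$, the two horizontal parts adjacent to each annulus leave it on opposite sides. So tilting the annuli makes $\Sigma$ a smooth closed surface transverse to the flow.

After an isotopy we may assume that $h$ and the lift of \eqref{eq:monodromy} agree on $a_\pm$, and they are then isotopic relative to these curves. So $(N,\Sigma)$ is the orientation double cover of the analogous pair for \eqref{eq:monodromy}. In that pair the surface is connected and has Euler characteristic $2-2g$. Its complement is connected, and is orientable by the second condition on $f_0$. Consequently:
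\begin{itemize}
\item $\Sigma$ has two components, each of genus $g$, and $dt$ restricts to a primitive integral class on each.
\item $\Sigma$ cuts $N$ into two parts $N_\pm$ that are exchanged by $\iota$. The flow enters each through one component of $\Sigma$ and exits through the other.
\item $N_+$ contains the tori of $K_+$ and $p_+$.
\end{itemize}

\subsection{Choosing slopes}
Given an orientation of $N$, choose the sign of $\vartheta$ near each boundary torus so that $dt\wedge dr\wedge d\vartheta>0$. The direction $\del_t$ is the \define{degeneracy slope}. Every other slope is the kernel of $dt+m\,d\vartheta$ for a unique $m\in\R$, and we label it by $m$. The slope of the fiber is $0$. Reversing the orientation of $N$ changes the sign of every label.

On the torus of $K_+$, let $\mu$ be the meridian of the binding of the open book. It is not the slope of the fiber, and by Proposition~\ref{prop:monodromy}(2) it is not the degeneracy slope. \emph{We orient $N$ so that $\mu<0$.} On the torus of $p_+$ we set $\mu=0$. On each of these two tori, choose a slope $s$ that is represented by closed curves, meets the degeneracy slope at least three times, and satisfies
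\begin{equation}\label{eq:slopes}
s<\mu\le0.
\end{equation}
These slopes can be taken arbitrarily long.

It is convenient to make the boundary flows nearly linear. The coordinate $\vartheta$ varies by at most $\pi/2$ along any solution of \eqref{eq:local}. Replace it by its average over the next $L$ units of time under the equation for $\dot\vartheta$. The result is again an angular coordinate modulo the same lattice, and its derivative along the flow has absolute value at most $\pi/2L$. We continue to call it $\vartheta$. Taking $L$ large, we have on a collar of each of the two tori that
\begin{equation}\label{eq:transverse}
dt+m\,d\vartheta\ \text{ is positive on the flow whenever }\ s-1\le m\le0.
\end{equation}

To \define{fill} along $m\in\{s,\mu\}$, choose linear coordinates $\tau,\theta\in\R/2\pi\Z$ on the torus so that $d\tau$ is a positive multiple of $dt+m\,d\vartheta$ and $d\tau\wedge dr\wedge d\theta>0$. Reparameterize so that $\dot\tau=1$ near the torus, and collapse the boundary circles on which $\tau$ is constant. With $(\tau,re^{i\theta})$ as smooth coordinates, the result is generated by a Lipschitz vector field of the form $\del_\tau+O(r)$. This is Fried's surgery \cite{Fri83}.

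Let $B$ and $B_\mu$ be the pieces obtained from $N_+$ by filling along the slopes $s$ and $\mu$, respectively. Let
\[
M=B\cup\iota B
\]
be the symmetric filling of $N$, and let $\phi$ be its flow.

\begin{lemma}\label{lem:summand}
The piece $B_\mu$ has $Y$ as a connected summand.
\end{lemma}

\begin{proof}
Filling along the slopes $\mu$ forgets the marked point and restores the binding. So $B_\mu$ is the manifold of the open book $(F,f\circ T_a^n)$, cut along $R\cup(a\times[0,1])$. This open book is a boundary connected sum with an open book for $Y$ whose page misses $R$. The corresponding punctured copy of $Y$ is disjoint from the surface along which we cut.
\end{proof}

\begin{lemma}\label{lem:flow}
The flow $\phi$ is a transitive pseudo-Anosov flow without perfect fits. Every dynamic blowup of $\phi$ leaves the four cores of the filling unchanged.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:monodromy}(4), the stable prongs trace out a single curve on each boundary torus. So each core has $q\ge3$ stable prongs, where $q$ is the intersection number of $s$ with the degeneracy slope, and its return map permutes them in a single cycle. Hence $\phi$ is pseudo-Anosov, and it is transitive because the suspension flow is.

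A perfect fit rectangle is a properly embedded rectangle in the flow space with one corner removed. After shrinking it, we may assume that it misses all singular orbits, and these include the cores. It then lifts to the flow space of the suspension, which is the universal cover of the punctured fiber. There its sides have finite flat length, so the missing corner exists in the metric completion. That point determines an orbit of $\phi$ on which the rectangle accumulates, contradicting properness.

Finally, consider the tree of a blowup at a core. The return map acts on it as a rotation of order $q$, which fixes a vertex $v$ and freely permutes the branches at $v$. A branch containing another vertex would have at least three ends, giving at least $3q$ ends in all. There are only $2q$, so the tree is a star.
\end{proof}

\section{The obstruction}\label{sec:obstruction}

The main theorems follow from the next proposition. By Lemma~\ref{lem:flow}, a dynamic blowup of $\phi$ alters the flow only near singular orbits of the suspension. It is therefore still transverse to $\Sigma$, the form $dt$ is still positive on it, and it still induces a flow on $B_\mu$.

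\begin{proposition}[One sign is forbidden]\label{prop:forbidden}
Let $\psi$ be $\phi$ or a dynamic blowup of $\phi$. Then $B$ carries no tight negative contact structure transverse to $\psi$.
\end{proposition}

\begin{proof}
Suppose that $\xi_-$ is such a contact structure. Since $\psi$ is transitive, the orbits that run from $\del_-B$ to $\del_+B$ are dense in $B$. The same is then true in $B_\mu$.

\smallskip
\emph{Step 1: normalizing the boundary.}
In a thin collar of $\del B$, replace the flow by a nearby one that is smooth near $\del B$ and still crosses the collar. We may assume that it is transverse to $\xi_-$ and that $dt$ is positive on it. Using Lemma~\ref{lem:sources}, trim $B$ so that $\xi_-$ induces saddle forms on its two boundary components. This changes neither the topology of the piece nor the density of crossing orbits, and we keep the same notation. Tightness of $\xi_-$ will not be used again.

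\smallskip
\emph{Step 2: a negative contact structure on $B_\mu$.}
Consider one of the two cores in $B$, with coordinates $\tau$ and $x+iy=re^{i\theta}$. Near the core, $\xi_-=\ker(d\tau+\beta)$, where $\beta=\beta_1dx+\beta_2dy$. Pull $\xi_-$ back by the map that adds to $\tau$ the function
\[
-\beta_1(\tau,0)\,x-\beta_2(\tau,0)\,y,
\]
cut off at a small radius $\delta$. This map is a diffeomorphism that preserves the direction of $\del_\tau$, and its derivative and inverse derivative are bounded independently of $\delta$. As the flow is $\del_\tau+O(r)$, transversality is retained for small $\delta$.

We now have $\beta=O(r)$, and the contact condition says that $d\beta(\del_x,\del_y)<0$ along the core. Replace $\beta$ by $(1-\sigma)\beta-\sigma r^2d\theta$ for a slow cutoff $\sigma$. The terms involving $d\sigma$ are $O(|r\sigma'|)$, so the result is still a transverse negative contact structure. Thus we may assume that $\xi_-=\ker(d\tau-r^2d\theta)$ near the core.

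In other words, for $r\le r_0$ we have $\xi_-=\ker(dt+m(r)\,d\vartheta)$, where $m(0)=s$ and $s-1\le m\le s$. For any form of this type,
\begin{equation}\label{eq:twist}
(dt+m\,d\vartheta)\wedge d(dt+m\,d\vartheta)=m'(r)\,dt\wedge dr\wedge d\vartheta.
\end{equation}
Because $s<\mu$, we can replace $m$ by a function with $m(0)=\mu$ and with $m'<0$ for $r>0$, which agrees with the old one near $r_0$. Near $r=0$ we choose it to describe $\ker(d\tau-r^2d\theta)$ in the coordinates of the filling along $\mu$. Doing this at both cores gives a smooth negative contact structure on $B_\mu$, which we still call $\xi_-$. It is transverse to the flow by \eqref{eq:transverse}.

\smallskip
\emph{Step 3: a positive confoliation on $B_\mu$.}
Away from the collar of $K_+$, let $\xi_+=\ker dt$. This extends over the core at $p_+$, where $\mu=0$. In the collar of $K_+$, let $\xi_+=\ker(dt+m(r)\,d\vartheta)$, where $m$ is nondecreasing, equals $\mu<0$ near $r=0$, and equals $0$ near the other end of the collar. Near the core this is the plane field tangent to the meridian disks. By \eqref{eq:twist} and \eqref{eq:transverse}, $\xi_+$ is a smooth positive confoliation transverse to the flow.

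\smallskip
\emph{Step 4: closing up.}
The restrictions of $dt$ to $\del_\pm B_\mu$ represent primitive classes on surfaces of the same genus. So there is an orientation-preserving diffeomorphism $\del_+B_\mu\to\del_-B_\mu$ that matches these classes. Use it to attach a product $\Sigma_g\times[0,H]$, with flow $\del_z$, leading from $\del_+B_\mu$ back to $\del_-B_\mu$. Let $M'$ be the resulting closed oriented manifold.

Extend $\xi_-$ over the product by a path from Proposition~\ref{prop:join}, followed by $j$ periods of a loop from Lemma~\ref{lem:loop}. Here we use the versions of these results for negative contact structures, and the choice of $j$ determines $H$. To extend $\xi_+$, note that in flow collars of the two ends we can write $dt=\eta+du$, where $\eta$ is one fixed closed form on $\Sigma_g$ and $\del_zu>0$. We are free to add a constant to $u$ at either end. So $u$ extends over the product with $\del_zu>0$, and with $u-z$ constant on the periodic part, apart from a short transition at its end. We set $\xi_+=\ker(\eta+du)$ on the product.

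By periodicity, there is an $\epsilon>0$, independent of $j$, such that $\del_z+v$ is positively transverse to both plane fields on the periodic part whenever $v$ is tangent to $\Sigma_g$ and $|v|\le\epsilon$. Take $j$ large. Then every point of $\del_+B_\mu$ can be joined through the product to every point of $\del_-B_\mu$ by an arc positively transverse to both plane fields. Since crossing orbits are dense, each point of $B_\mu$ lies on such an arc from $\del_-B_\mu$ to $\del_+B_\mu$. It follows that each point of $M'$ lies on a loop positively transverse to both $\xi_+$ and $\xi_-$.

By Lemma~\ref{lem:pairs}(1), some closed $2$--form is positive on $\xi_+$ and $\xi_-$. By Lemma~\ref{lem:summand}, $M'$ has $Y$ as a connected summand, so it is not $S^2\times S^1$. Theorem~\ref{th:approx} then lets us perturb $\xi_+$ to a positive contact structure on which this $2$--form is still positive. That structure is tight by Lemma~\ref{lem:pairs}(2), contradicting Theorem~\ref{th:EH}.
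\end{proof}

\subsection{Proofs of Theorem~\ref{th:main} and Theorem~\ref{th:piece}}

\begin{proof}[Proof of Theorem~\ref{th:piece}]
Suppose that a nonwandering flow on a closed, oriented, irreducible manifold contains a copy of $B$ and is transverse to a foliation. By Theorem~\ref{th:approx}, it is transverse to contact structures of both signs, and these are tight by Lemma~\ref{lem:pairs}. One of them restricts to a tight negative contact structure on $B$, contrary to Proposition~\ref{prop:forbidden}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take the slopes in \eqref{eq:slopes} to be long. By Thurston's Dehn surgery theorem, $M$ is hyperbolic, and infinitely many manifolds arise because the cores become arbitrarily short geodesics. By Lemma~\ref{lem:flow}, $\phi$ is a pseudo-Anosov flow without perfect fits. Either component of $\Sigma$ proves $(1)$.

Let $\psi$ be a possibly trivial dynamic blowup of $\phi$. By Proposition~\ref{prop:forbidden}, $\psi$ is not transverse to a tight negative contact structure. Since $\iota$ reverses orientation, the same proposition applied to $\iota_*\psi$ shows that $\psi$ is not transverse to a tight positive one. A foliation transverse to $\psi$ would give both, by Theorem~\ref{th:approx} and Lemma~\ref{lem:pairs}. This proves $(2)$.

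Finally, suppose that $\xi$ is any contact structure transverse to $\phi$. As $\iota$ preserves $\phi$ and reverses orientation, $\iota^*\xi$ is a transverse contact structure of the opposite sign. By Lemma~\ref{lem:pairs}, $\xi$ is tight, contradicting $(2)$. This proves $(3)$. By Theorem~\ref{th:approx}, there is then no transverse confoliation of either sign, which is the last assertion of the theorem.
\end{proof}

\end{document}
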